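# Trivial centralizers are open and dense among $C^r$ Axiom A diffeomorphisms, $r\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any closed connected manifold, and for every $2\le r\le\infty$, an open and dense set of $C^r$ Axiom A diffeomorphisms without cycles commute with no $C^1$ diffeomorphism other than their own powers.

## 1. Introduction

Let $M$ be a closed connected smooth manifold of dimension $n\ge1$. Let $\mathcal A^r$ be the open set of $C^r$ Axiom A diffeomorphisms of $M$ with no cycles. It includes the Anosov and the Morse–Smale diffeomorphisms. Smale [Sm] asked whether a typical $C^r$ diffeomorphism has trivial centralizer in $\mathrm{Diff}^r(M)$, that is, commutes only with its powers.

The best previous results that I know are the following.

* **$r=\infty$.** Palis and Yoccoz [PY1] proved that trivial centralizer is *residual* among Axiom A diffeomorphisms with strong transversality. They obtained an open and dense set on surfaces, in the presence of a periodic sink or source, and for Anosov diffeomorphisms of tori [PY2]. Fisher [F1] replaced strong transversality by the no-cycle condition.
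* **$2\le r<\infty$.** An open and dense set is known on the circle (Kopell [Ko]) and in $\mathcal A^r$ for surfaces (Fisher [F1]). In higher dimension, Fisher [F2] treated basins of non-Anosov codimension-one attractors. Rocha and Varandas [RV] proved residual triviality of the centralizer *restricted to a basic set*, which covers transitive Anosov diffeomorphisms.
* **$r=1$.** Trivial centralizer is residual, by Togawa [To] for Axiom A and by Bonatti, Crovisier and Wilkinson [BCW1] in general. Bakker and Fisher [BF] found open sets with trivial centralizer on $\mathbb T^2,\mathbb T^3,\mathbb T^4$.

**Theorem.** *There is a $C^2$-open set $\mathcal T\subset\mathcal A^2$ such that:*

1. *every $C^1$ diffeomorphism commuting with some $f\in\mathcal T$ is a power of $f$;*
2. *$\mathcal T\cap\mathcal A^r$ is $C^r$-open and $C^r$-dense in $\mathcal A^r$ for every $r\in\{2,3,\dots,\infty\}$.*

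For $r=\infty$, this replaces "residual" by "open and dense" in the theorems of [PY1] and [F1], with no sink or source required. For finite $r\ge2$ and $n\ge3$, to my knowledge even density was unknown, already for Morse–Smale diffeomorphisms. The theorem also covers Anosov diffeomorphisms of any manifold, and it controls the whole $C^1$ centralizer. It fails for $r=1$: on the circle, the diffeomorphisms with trivial centralizer have empty $C^1$-interior [BCVW].

**Method.** We use a sum $\Delta$ of logarithmic Jacobians around quadrilaterals of stable and unstable manifolds. It is a periodic cycle functional in the sense of Katok and Kononenko [KK], and in dimension one it is a form of the Mather invariant. It is preserved by $C^1$ symmetries and is continuous in $f$ for the $C^2$ topology. We show that generic nondegeneracy of $\Delta$ at one smooth $f$ gives uniform bounds on the symmetries of all $C^2$-nearby maps, and that these bounds force triviality. The use of eigenvalues at a periodic point together with homoclinic points goes back to [Ko] and [PY1].

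## 2. Preliminaries

### 2.1. Standard facts

We use the following facts from hyperbolic theory [HPS, KH, Sh].

**(H1)** A basic set $\Lambda_f$ has a continuation for $f'$ near $f$, with conjugacy $h_{f'}:\Lambda_f\to\Lambda_{f'}$. These conjugacies are uniformly Hölder and satisfy $d_{C^0}(h_{f'},h_{f''})\le C\,d_{C^0}(f',f'')$. The map $h_{f'}$ fixes every point whose $f$-orbit is also an $f'$-orbit.

**(H2)** For $f\in\mathcal A^2$, the basins of the attractors have dense union. Each basin is foliated by stable manifolds. The local leaves depend continuously in the $C^1$ topology on the point and on $f$, and Hölder continuously in the $C^0$ topology on the point. The action of $f$ on the basin minus the attractor is free and properly discontinuous. The symmetric statements hold for repellers.

**(H3)** Let $p$ be a periodic point of an attractor $\Lambda$. The stable manifold of its orbit is dense in the basin, and the unstable manifold of its orbit is a dense subset of $\Lambda$. The intersections of $W^s(p)$ and $W^u(p)$ are transverse and are dense in $W^u(p)$.

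We also use Sternberg's theorem [St]: a $C^\infty$ diffeomorphism is smoothly linearizable at a nonresonant hyperbolic fixed point. Nonresonance at a given periodic point is a $C^\infty$-dense condition.

Convergence inside an invariant manifold always refers to the leaf topology. The constants $C>0$ and $\theta\in(0,1)$ are locally uniform in $f$ and may change from line to line.

### 2.2. Reduction to two propositions

For a dense set of $f_0\in\mathcal A^\infty$, each attractor $\Lambda$ contains a periodic point $p$, of period $\ell$ say, such that:

* the eigenvalues of $Df_0^\ell(p)$ are simple, and have distinct moduli except for complex conjugate pairs;
* $|\det Df_0^\ell(p)|$ differs from its value on every other orbit of period $\ell$.

Fix such an $f_0$ and a small $C^2$-neighbourhood $\mathcal U\subset\mathcal A^2$ in which these properties persist. We often omit the dependence of $p$ and $\Lambda$ on $f\in\mathcal U$. Put
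$$F=f^\ell,\qquad G_f=\{g\in\mathrm{Diff}^1(M): gf=fg,\ g(p)=p\}.$$
A $C^1$ diffeomorphism commuting with $f$ preserves the orbit of $p$, so it is a power of $f$ times an element of $G_f$. By (H3), it preserves $\Lambda$.

Call a subset of $\mathcal U$ *large* if it is $C^2$-open and its smooth elements are $C^\infty$-dense in $\mathcal U\cap\mathcal A^\infty$. Finite intersections of large sets are large. *Generic* always refers to smooth maps and the $C^\infty$ topology.

**Proposition A.** *If $\Lambda$ is not a periodic orbit, then for a large set of $f$, every $g\in G_f$ agrees on $\Lambda$ with a power of $F$.*

**Proposition B.** *If $\Lambda\ne M$, then for a large set of $f$, every $g\in G_f$ agrees on $W^s(p)$ with a power of $F$.*

*Proof of the Theorem.* Take $f$ in the intersection of these large sets over all attractors, and let $g\in\mathrm{Diff}^1(M)$ commute with $f$. By (H3), $g$ equals some $f^k$ on each basin.

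We glue the basins in the spirit of [BCW2]. The maps $g$ and $f^k$ have the same 1-jet on the closure of the basin. If two such closures, with exponents $k$ and $k'$, meet at $x$, then $f^{k-k'}(x)=x$ and $Df^{k-k'}(x)=I$. Periodic points are hyperbolic, so $k=k'$. These finitely many closed sets cover the connected manifold $M$, so $g$ is a power of $f$.

Let $\mathcal T$ be the $C^2$-interior of the set of $f\in\mathcal A^2$ satisfying conclusion 1. We have shown that $\mathcal T\cap\mathcal A^\infty$ is dense in $\mathcal A^\infty$, which is dense in every $\mathcal A^r$. ∎

### 2.3. Strong stable foliations

Put $s=\dim W^s(p)$. Write $E^s_p=V_1\oplus\dots\oplus V_q$, where $V_j\cong\mathbb R$ or $\mathbb C$ and $DF(p)$ acts on $V_j$ as a scalar $\lambda_j$, with increasing moduli. For $g\in G_f$, the derivative $Dg(p)$ acts on $V_j$ as a scalar $\mu_j(g)$. Each $\mu_j$ is a homomorphism. Choose constants, valid throughout $\mathcal U$, with
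$$0<r_0<|\lambda_1|<r_1<\dots<|\lambda_q|<r_q<1,\qquad |\lambda_q|<\sigma<1,\qquad \sigma r_j<|\lambda_j|.$$

Let $D=D_f$ be a small closed disc about $p$ in $W^s(p)$. We write it as a graph over a fixed Euclidean ball in a fixed chart, and identify it with that ball. We may assume that $F(D)\subset\operatorname{int}D$ and that $F|D$ is $\sigma$-Lipschitz. A subset of $W^s(p)$ is *bounded* if it lies in some $F^{-k}D$. For sequences with varying $f$, we require a single $k$.

For $x\in W^s(p)$, let
$$W^j(x)=\{y: d(F^kx,F^ky)=O(r_j^k)\text{ as }k\to+\infty\}.$$
Thus $W^0(x)=\{x\}$ and $W^q(x)=W^s(p)$. By the strong stable manifold theorem [HPS], the $W^j$ are foliations with $C^1$ leaves of dimension $d_j=\dim(V_1\oplus\dots\oplus V_j)$, depending continuously on $(f,x)$. If $D$ and $\mathcal U$ are small, each leaf meets $D$ within a single $C^1$ graph of small slope, on which $|F^kx-F^ky|\le Cr_j^k|x-y|$.

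**Lemma 1.** *For $1\le j\le q$ there are vectors $\xi_j(x,y)\in V_j$, defined for $y\in W^j(x)$, with the following properties.*

(a) *$\xi_j$ is continuous in $(f,x,y)$, and $|\xi_j(x,y)|\le C|x-y|$ for $x,y\in D$.*

(b) *$\xi_j(x,y)+\xi_j(y,z)=\xi_j(x,z)$, and $\xi_j(x,y)=0$ if and only if $y\in W^{j-1}(x)$.*

(c) *Every $g\in G_f$ preserves the foliation $W^j$, and $\xi_j(gx,gy)=\mu_j(g)\xi_j(x,y)$.*

(d) *If $\mu_j(g)=1$ for all $j$, then $g$ fixes every point of $W^s(p)$ whose $g$-orbit is bounded.*

*Proof.* After iterating, we may assume $x,y\in D$. Put $v_k=F^ky-F^kx$. Since $F$ is $C^2$,
$$v_{k+1}=DF(p)v_k+O(\sigma^k|v_k|).$$
Suppose $v_k=O(\rho^k)$ with $\rho\le r_j$, and let $v_k^i$ be the component in $V_i$. The increments of $\lambda_i^{-k}v_k^i$ are $O((\sigma\rho/|\lambda_i|)^k)$. For $i\ge j$ this sequence therefore converges, and for $i>j$ its limit is zero. Define $\xi_j(x,y)$ to be the limit for $i=j$. Summing the increments from $k$ to $\infty$ when $i\ge j$, and from $0$ to $k$ when $i<j$, gives
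$$v_k=\lambda_j^k\xi_j(x,y)+O\big(\max(\sigma\rho,r_{j-1})^k\big).\tag{1}$$

For $\rho=r_j$ the estimates are uniform and proportional to $|x-y|$, which proves (a). Additivity is clear, as is the vanishing of $\xi_j$ on leaves of $W^{j-1}$. If $\xi_j(x,y)=0$, finitely many applications of (1) give $v_k=O(r_{j-1}^k)$. This proves (b).

Part (c) follows from (1) and $F^kgy-F^kgx=(Dg(p)+o(1))v_k$.

For (d), suppose $gx\ne x$, and take the least $j$ with $gx\in W^j(x)$. Then $\xi_j(x,g^kx)=k\,\xi_j(x,gx)$ is unbounded, and so is the orbit. ∎

The map $\xi_1(p,\cdot):W^1(p)\to V_1$ is injective, hence open, and it conjugates $F$ to $\lambda_1$. It is therefore a homeomorphism, depending continuously on $f$. In this coordinate $g$ acts as multiplication by $\mu_1(g)$.

Applying all this to $f^{-1}$ gives objects $\hat W^j,\hat\xi_j,\hat\mu_j$ on $W^u(p)$.

### 2.4. The invariant

Fix a smooth volume and put $\varphi_f=\log|\det Df|$. For $x\in W^s(p)$, $z\in W^u(p)$ and $y\in W^u(x)\cap W^s(z)$, define
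$$\Delta(x,y,z)=\sum_{k\in\mathbb Z}\big[\varphi_f(f^ky)-\varphi_f(f^kx)-\varphi_f(f^kz)+\varphi_f(f^kp)\big].$$

In all the families used below, the $k$-th term is $O(\theta^{|k|})$ locally uniformly. Hence $\Delta$ is continuous in $(f,x,y,z)$, with the $C^2$ topology on $f$. It is also Hölder in $(x,y,z)$, with locally uniform constants: truncating at $|k|\le m$ shows that a displacement $\eta$ changes it by $O(C^m\eta+\theta^m)$, for every $m$.

Adding $\psi\circ f-\psi$ to $\varphi_f$, with $\psi$ continuous, does not change $\Delta$, by telescoping. So $\Delta$ is independent of the volume. For $g\in G_f$ we have $\varphi_f\circ g-\varphi_f=\psi\circ f-\psi$ with $\psi=\log|\det Dg|$. Therefore
$$\Delta(gx,gy,gz)=\Delta(x,y,z).\tag{2}$$

**Lemma 2.** *Let $\beta,\beta':[0,1]\to\Lambda$ be paths with $\beta(0)=\beta'(0)$. If $d(f^k\beta(t),f^k\beta'(t))\to0$ uniformly in $t$ as $|k|\to\infty$, then $\beta=\beta'$.*

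*Proof.* The set where the paths agree is closed. Near a point of that set, the two entire orbits stay within an expansivity constant of each other. So the set is also open. ∎

## 3. Proof of Proposition A

Put $X=\Lambda\cap W^s(p)$ and $Y=\Lambda\cap W^u(p)$. Since $\Lambda$ is an attractor, $Y=W^u(p)$. Use an adapted metric, write $|\cdot|$ for leaf distance to $p$, and let $X(\varepsilon),Y(\varepsilon)$ be the closed $\varepsilon$-balls.

Fix a small $\delta$ such that $[x,z]=W^u_{loc}(x)\cap W^s_{loc}(z)$ is defined on $X(3\delta)\times Y(3\delta)$. Write
$$\Delta(x,z)=\Delta(x,[x,z],z).$$
This vanishes if $x=p$ or $z=p$.

Let $g\in G_f$, with $x,gx\in X(\delta)$. Suppose that a path $\gamma$ joins $p$ to $z$, and that both $\gamma$ and $g\gamma$ lie in $Y(\delta)$. Lemma 2, applied to $g[x,\gamma]$ and $[gx,g\gamma]$, shows that these paths coincide. By (2),
$$\Delta(gx,gz)=\Delta(x,z).\tag{3}$$

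### 3.1. Generic nondegeneracy

Call $z\in Y$ *non-returning* if its forward $f$-orbit does not accumulate at $p$. The next lemma holds for any basic set, so it also applies to $f^{-1}$.

**Lemma 3.** *Let $f$ be smooth, with $F$ smoothly linearizable at $p$. Let $E\subset Y$ contain infinitely many $F$-orbits of non-returning points, and let $0<\varepsilon<\delta$. Then there are $f'$ arbitrarily $C^\infty$-close to $f$, and points $z_1,\dots,z_N\in E$ arbitrarily close to $p$, such that:*

* *the orbits of $p,z_1,\dots,z_N$ are the same for $f$ and $f'$;*
* *for every $x\in X_{f'}$ with $\varepsilon\le|x|\le\delta$, some $\Delta_{f'}(x,z_b)$ is nonzero.*

*Proof.* By (H1) and §2.4, the functions $x\mapsto\Delta_{f'}(h_{f'}x,h_{f'}z)$ are uniformly $\alpha$-Hölder, for some $\alpha>0$ and all $f'$ near $f$. Fix $N>2s/\alpha$, and put $K=\{x\in W^s(p):\varepsilon/2\le|x|\le2\delta\}$.

*The perturbation.* Extend the linearization along $W^s(p)$ by iteration. This gives a product chart $(v,w)$ containing the local stable manifold of radius $3\delta$, in which $F(v,w)=(Av,Bw)$ with $A$ and $B^{-1}$ contractions. Take the chart thin in the $w$ direction, so that it is disjoint from its $f^k$-images for $0<k<\ell$. Use a volume that is standard in the chart.

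Choose non-returning points $\zeta_1,\dots,\zeta_N$ near $p$ on the $w$-axis, on distinct $F$-orbits contained in $E$. Choose small closed balls $U_b$ about them in that axis, with all the sets $B^kU_b$ pairwise disjoint, and put $U=\bigcup U_b$. For small $t\in\mathbb R^N$, let $\Phi_t$ be a smooth family of diffeomorphisms supported in $U$, with $\Phi_0=\mathrm{id}$ and $\log\det D\Phi_t=t_b$ on a fixed neighbourhood of $\zeta_b$. Let $\chi(v)$ be a compactly supported cutoff, equal to $1$ near $K$ and to $0$ near $0$.

For large $m$, put $\tau=e^{-m^2}$ and $z_b=F^{-m}\zeta_b$. For $t\in[0,\tau]^N$, put
$$\phi_t(v,w)=\big(v,\,B^{-m}\Phi_{\chi(v)t}(B^mw)\big),\qquad f_t=f\circ\phi_t,\qquad h_t=h_{f_t}.$$
For each $r$ we have $\|\phi_t-\mathrm{id}\|_{C^r}\le C_r^m\tau$, so $f_t\to f$ in $C^\infty$ as $m\to\infty$, uniformly in $t$.

The support of $\phi_t$ lies in $\Sigma=\operatorname{supp}\chi\times B^{-m}U$. As $m\to\infty$, this set approaches $\operatorname{supp}\chi\times\{0\}$, a compact subset of $W^s(p)\setminus\{p\}$. That subset misses the orbit closure of each $\zeta_b$. So for large $m$ the orbits of $p$ and $z_b$ miss $\Sigma$, and $h_t$ fixes them.

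For $x\in X\cap K$, define $\Psi(x,t)=\big(\Delta_{f_t}(h_tx,z_b)\big)_{b=1}^N$. We claim that
$$\Psi(x,t)-\Psi(x,t')=t-t'+o(|t-t'|)\quad\text{whenever }|t-t'|\ge\tau^2,\tag{4}$$
uniformly as $m\to\infty$.

*Proof of (4).* Put $\omega=\log\det D\phi_t-\log\det D\phi_{t'}$. Then $\omega(v,w)=\tilde\omega(v,B^mw)$, where $\tilde\omega$ has Lipschitz constant at most $C|t-t'|$, independently of $m$. Near $K\times\{\zeta_b\}$ we have $\tilde\omega=t_b-t_b'$.

Both $d_{C^0}(\phi_t,\phi_{t'})$ and $d_{C^0}(h_t,h_{t'})$ are $O(\theta^m|t-t'|)$. The functions $\varphi_{f_t}$ are uniformly Lipschitz, and $|\omega\circ h_t-\omega|\le C^m\tau|t-t'|$. Consequently, on $\Lambda$,
$$\varphi_{f_t}\circ h_t-\varphi_{f_{t'}}\circ h_{t'}=\omega+O(\theta^m|t-t'|).$$
Truncate the sums defining $\Psi$ at $|k|\le m^3$. The tails are $O(\theta^{m^3})=o(\tau^2)$. With $y=[x,z_b]$ computed for $f$, we obtain
$$\Psi_b(x,t)-\Psi_b(x,t')=\sum_{|k|\le m^3}\big[\omega(f^ky)-\omega(f^kx)\big]+o(|t-t'|).$$

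We have $d(x,y)\to0$. The points $F^iy=[F^ix,F^{i-m}\zeta_b]$, $0\le i\le m$, lie in the chart, and $F^my\to\zeta_b$. So the term $k=0$ equals $t_b-t_b'$.

By the choice of $U$, a point of $\Sigma$ meets neither $\Sigma$ nor the $v$-axis during its next $m\ell$ iterates. After time $m\ell$, the orbit of $y$ is $o(1)$-close to that of $\zeta_b$. The forward orbit of $x$ also misses $\Sigma$. Hence all terms with $k>0$ vanish.

Finally, suppose $k>0$ and one of $f^{-k}x,f^{-k}y$ lies in $\Sigma$. Since $x$ is on the $v$-axis and $y\in\Sigma$, the preceding observation gives $k>m\ell$. The two backward orbits are $o(1)$-close, so both points stay in the chart for their next $m$ iterates under $F$. For each of them, $B^mw$ is thus the $w$-coordinate of its $F^m$-image. Therefore
$$|\omega(f^{-k}y)-\omega(f^{-k}x)|\le C|t-t'|\,\theta^{k-m\ell}d(x,y).$$
These terms sum to $o(|t-t'|)$, which proves (4).

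*Counting.* Suppose that each $t\in\tau^2\mathbb Z^N\cap[0,\tau]^N$ admits $x(t)\in X\cap K$ with $\Psi(x(t),t)=0$. By (4) and Hölder continuity, the points $x(t)$ are $C^{-1}\tau^{2/\alpha}$-separated in an $s$-dimensional disc. Hence $\tau^{-N}\le C\tau^{-2s/\alpha}$, which is false for large $m$.

So for some $t$, the map $\Psi(\cdot,t)$ has no zero. Since $h_t(X\cap K)$ contains every $x\in X_{f_t}$ with $\varepsilon\le|x|\le\delta$, we can take $f'=f_t$. ∎

**Lemma 4.** *A generic $f\in\mathcal U$ has the following properties.*

(N1) *For each $x\in X(\delta)\setminus\{p\}$, there are $z\in\hat W^1(p)$ arbitrarily close to $p$ with $\Delta(x,z)\ne0$.*

(N2) *For each $z\in Y(\delta)\setminus\{p\}$, there are $x\in X$ arbitrarily close to $p$ with $\Delta(x,z)\ne0$.*

(N3) *The function $S(y)=\Delta(p,y,p)$ takes different values on different $F$-orbits of homoclinic points $y\in (X\cap Y)\setminus\{p\}$.*

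*Proof.* We first show that every arc in $Y$ contains a non-returning point. Fix a small $\eta$. Choose $e$ such that $f^e$ sends every unstable arc in $\Lambda$ of diameter at least $\eta$ to an arc of diameter greater than $5\eta$. The latter arc has a point at distance greater than $2\eta$ from the orbit of $p$. So it has a subarc of diameter $\eta$ that stays at distance at least $\eta$ from that orbit. Start with a long iterate of the given arc and repeat. The resulting nested subarcs contain a non-returning point.

It follows that $\hat W^1(p)$ contains infinitely many non-returning orbits. For fixed $\varepsilon$, consider the condition that every $x\in X$ with $\varepsilon\le|x|\le\delta$ admits $z\in\hat W^1(p)$ with $|z|<\varepsilon$ and $\Delta(x,z)\ne0$. It is open by compactness. It is dense by Lemma 3, because the points $z_b$, whose orbits are unchanged, remain in $\hat W^1(p)$. Intersecting over a sequence $\varepsilon\to0$ gives (N1).

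For (N2), apply the same argument to $f^{-1}$, with $E=X$. Time reversal only changes the sign of $\Delta$. The required non-returning points are intersections of $W^s(p)$ with the unstable manifolds of the infinitely many other periodic orbits of $\Lambda$.

For (N3), there are countably many pairs of homoclinic orbits, and each inequality $S(y)\ne S(y')$ is open. It is dense because we can change the Jacobian at $y$, keeping $f(y)$ fixed, inside a ball that misses the rest of both orbits and the orbit of $p$. ∎

### 3.2. Uniform bounds and triviality

Fix $f$ as in Lemma 4, and let $f_i\to f$ in $C^2$. A subscript $i$ indicates the object belonging to $f_i$. It suffices to prove the conclusion of Proposition A for $f_i$ with $i$ large, for then $f$ is a $C^2$-interior point of the set where that conclusion holds.

Fix $L_0>|\hat\mu_1(F)|$. Call $g\in G_i$ *normalized* if $L_0^{-1}\le|\hat\mu_1(g)|\le L_0$. Inverses of normalized elements are normalized. For large $i$, every element of $G_i$ is a normalized one times a power of $F_i$.

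**Lemma 5.** *Let $g_i\in G_i$ be normalized. In both $X_i$ and $Y_i$, the maps $g_i$ take sequences tending to $p$ to sequences tending to $p$, and bounded sequences to bounded sequences.*

*Proof.* We pass to subsequences freely. Suppose $x_i\to p$ in $X_i$, but $g_ix_i\notin X_i(\varepsilon)$ for some $\varepsilon\le\delta$. Replace $x_i$ by its first forward $F_i$-iterate whose $g_i$-image lies in $X_i(\varepsilon)$. Then $x_i\to p$ and $g_ix_i\to x'\in X(\delta)\setminus\{p\}$.

By (N1), choose $z'\in\hat W^1(p)$ very close to $p$ with $\Delta(x',z')\ne0$. Take $z_i'\to z'$ in $\hat W_i^1(p)$. Since $g_i$ is normalized, the segment from $p$ to $z_i'$ in the coordinate $\hat\xi_1$, and its $g_i$-preimage, both lie in $Y_i(\delta)$. By (3),
$$\Delta_i(g_ix_i,z_i')=\Delta_i(x_i,g_i^{-1}z_i')\to0,$$
a contradiction.

Next suppose $z_i\to p$ in $Y_i$, but $g_iz_i\notin Y_i(\varepsilon)$. Stop the leaf geodesic from $p$ to $z_i$ when its image first reaches $\partial Y_i(\varepsilon)$, and rename its endpoint $z_i$. Then $g_iz_i\to z'\ne p$.

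By the first part, applied to $g_i^{-1}$, there is $\varepsilon'\in(0,\delta)$ with $g_i^{-1}X_i(\varepsilon')\subset X_i(\delta)$ for large $i$. By (N2), choose $x'\in X$ with $|x'|<\varepsilon'$ and $\Delta(x',z')\ne0$, and let $x_i'$ be its continuation. Again (3) gives a contradiction:
$$\Delta_i(x_i',g_iz_i)=\Delta_i(g_i^{-1}x_i',z_i)\to0.$$

Finally, suppose $x_i\in X_i$ is bounded and $g_ix_i$ is not. There are $k_i\to\infty$ with $g_iF_i^{k_i}x_i\notin X_i(\delta)$, although $F_i^{k_i}x_i\to p$. This was excluded above. The argument for $Y_i$ is the same. ∎

*Proof of Proposition A.* Let $y\ne p$ be a homoclinic point, with continuation $y_i$. If the $g_i$ are normalized, then $g_iy_i$ is bounded in both $X_i$ and $Y_i$. So it is the continuation of one of finitely many homoclinic points of $f$. By (2), $S_i(g_iy_i)=S_i(y_i)$. By (N3), for large $i$, every element of $G_i$ therefore maps $y_i$ into its own $F_i$-orbit.

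Fix one such point $y^0$, and let $H_i\subset G_i$ be the stabilizer of $y_i^0$. Then $G_i=H_i\langle F_i\rangle$ for large $i$.

For large $i$ we have $|\hat\mu_1|=1$ on $H_i$. Otherwise, taking powers gives normalized elements $g_iF_i^{-k_i}$ with $g_i\in H_i$ and $k_i\to+\infty$. They send $y_i^0$ to an unbounded sequence in $X_i$, contrary to Lemma 5.

Thus all elements of $H_i$ are normalized, and Lemma 5 has two consequences.

* For each homoclinic $y$, the group $H_i$ fixes $y_i$ when $i$ is large. Indeed, if $gy_i=F_i^ky_i$ with $k\ne0$, then the powers of $g$ move $y_i$ unboundedly.
* For each $\varepsilon>0$ there is $\varepsilon'\in(0,\varepsilon)$ such that, for large $i$, every element of $H_i$ maps $Y_i(\varepsilon')$ into $Y_i(\varepsilon)$.

Fix $j$. Choose $w\in\hat W^j(p)\setminus\hat W^{j-1}(p)$ near $p$, and put $c=|\hat\xi_j(p,w)|/2>0$. Take $\varepsilon$ very small compared with $c$, and take $\varepsilon'$ as above. By (H3), there is a homoclinic point $y$ so close to $w$ that, for large $i$, the leaf $\hat W_i^j(y_i)$ contains a point $z_i\in Y_i(\varepsilon')$ with $|\hat\xi_j(z_i,y_i)|>c$. For $g\in H_i$, Lemma 1 gives
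$$c\,|\hat\mu_j(g)-1|\le|\hat\xi_j(gz_i,y_i)-\hat\xi_j(z_i,y_i)|=|\hat\xi_j(gz_i,z_i)|\le C\varepsilon.$$
So the subgroup $\hat\mu_j(H_i)$ of $\mathbb C^*$ lies within distance $1/2$ of $1$, and is therefore trivial.

This holds for every $j$. By Lemma 1(d), $H_i$ fixes a neighbourhood of $p$ in $Y_i$ pointwise. By commutation and (H3), it fixes $\Lambda_i$ pointwise. ∎

## 4. Proof of Proposition B

Assume $\Lambda\ne M$. Let $\mathcal U_1$ be the large set of Proposition A, or $\mathcal U$ if $\Lambda$ is a periodic orbit. From now on all maps lie in $\mathcal U_1$.

Since $D$ is small, it has a neighbourhood in $M$ on which the projection $\pi$ to $W^u_{loc}(p)$ along local stable manifolds is defined. On $D$ we have $\pi\equiv p$. Let $T$ be a compact trapping neighbourhood of $\Lambda$, inside the basin, that contains the domain of $\pi$. Perturbations supported outside $T$ do not change $\Lambda$, $D$ or $\pi$, nor the restrictions of $W^j$ and $\xi_j$ to $D$.

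### 4.1. Test discs

Call $x\in\operatorname{int}D$ *regular* if it lies in the basin of a repeller and, with $u=\dim W^u(x)$,
$$\dim\big(T_xW^u(x)\cap T_xW^j(x)\big)=\max(0,u+d_j-n)\qquad(1\le j\le q).$$
This is an open condition on $(f,x)$. Regular points are not in $\Lambda$, since an attractor that is also a repeller equals $M$.

To a regular point we attach a small compact disc $Q(x)$ of positive dimension, with $x$ in its interior, and a map $\kappa_x$ on it. There are two cases.

* **Case I: $u+s>n$.** Let $j$ be least with $u+d_j>n$. Take $Q(x)$ to be a neighbourhood of $x$ in the transverse intersection $W^u_{loc}(x)\cap W^j_{loc}(x)$, and put $\kappa_x(y)=\xi_j(x,y)\in V_j$. For $g\in G_f$, let $a_g$ be multiplication by $\mu_j(g)$.
* **Case II: $u+s\le n$.** Take $Q(x)$ to be a neighbourhood of $x$ in $W^u(x)$, and put $\kappa_x(y)=\pi(y)\in W^u(p)$. Let $a_g=g|W^u(p)$. Here $s<n$, so $\Lambda$ is not a periodic orbit, and Proposition A gives $a_g=F^k$ for some $k$.

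Write $|\kappa|$ for the distance to the origin, which is $0$ in Case I and $p$ in Case II. In both cases put
$$\Theta_x(y)=\Delta(x,y,\pi y),\qquad y\in Q(x).$$

Every regular pair $(f,x)$ has an open product neighbourhood in $\mathcal U_1\times\operatorname{int}D$ on which the discs can be chosen continuously, with the following two properties. We call such a neighbourhood, with its discs, a *patch*.

**(P1)** $\kappa_x$ is injective on $Q(x)$.

**(P2)** If $f$ is smooth and $F$ is smoothly linearizable at $p$, then $\Theta_x(y)$ is a Hölder function of $(x,\kappa_x(y))$.

To see this, note that $y$ lies in $P\cap E$. Here $P=W^u_{loc}(x)$, while $E$ is the local leaf $W^{j-1}_{loc}(y)$ in Case I and the local stable leaf of $y$ in Case II. The leaf $E$ is determined by $(x,\kappa_x(y))$. If the patch and the discs are small, the tangent spaces of $P$ and $E$ near $x$ are close to two fixed subspaces with zero intersection. Hence, for all nearby points $y'$,
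$$d(y,y')\le C\big(\operatorname{dist}(y',P)+\operatorname{dist}(y',E)\big).$$
This gives (P1). Under the hypothesis of (P2), $P$ and $E$ depend Hölder continuously on $(x,\kappa_x(y))$. This follows from (H2) and, in Case I, from the fact that $W^{j-1}$ and $\xi_j$ are linear in linearizing coordinates. The inequality then shows that $y$ is a Hölder function of $(x,\kappa_x(y))$, and §2.4 gives (P2).

By (P1) and compactness, if $|\kappa_x(y)|$ is small enough then $y$ is within any prescribed distance of $x$, locally uniformly in $(f,x)$. In particular, $|\kappa_x|$ is locally uniformly bounded below on $\partial Q(x)$.

**Lemma 6.** *Let $(f,x)$ and $(f,x')$ lie in patches, with $x'=gx$ and $g\in G_f$. Let $\gamma$ be a path in $Q(x)$ starting at $x$, such that $a_g\kappa_x\gamma$ avoids $\kappa_{x'}(\partial Q(x'))$. Then $g\gamma\subset Q(x')$, and for $y\in\gamma$,*
$$\kappa_{x'}(gy)=a_g\kappa_x(y),\qquad\Theta_{x'}(gy)=\Theta_x(y).$$

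*Proof.* Since $gW^u(x)=W^u(x')$, both points have the same $u$, hence the same case and the same $j$. The path $g\gamma$ lies in $W^u(x')$, and in Case I also in $W^j(x')$. So it stays in $Q(x')$ until it meets the boundary.

Up to that time the first identity holds. In Case I this is Lemma 1(c). In Case II it is Lemma 2, applied to $\pi g\gamma$ and $g\pi\gamma$. By hypothesis, the boundary is therefore never reached. The second identity follows from (2). ∎

**Lemma 7.** *Let $f$ be smooth, $x$ regular, and $V$ a sufficiently small open ball about $x$ in $M$. Let $y_1,\dots,y_N$ be distinct points of $(Q(x)\cap V)\setminus\{x\}$. There is a smooth family $f_t$, for small $t\in\mathbb R^N$, with $f_0=f$, such that:*

* *$f_t$ differs from $f$ only in one iterate of $V$, which lies outside $T$;*
* *$Q(x)\cap V$ is unchanged, and each $\Theta_x(y_b)$ increases by $t_b$.*

*Proof.* Choose $e>0$ with $f^{-e}x\notin T$. Take $V$ so small that its iterates are pairwise disjoint and $f^{-e}V\cap T=\emptyset$. Put $f_t=f\circ\phi_t$, with $\phi_t$ supported in small disjoint balls in $f^{-e}(V\setminus\{x\})$ about the points $f^{-e}y_b$. Choose $\phi_t$ to preserve the smooth disc $f^{-e}W^u_{loc}(x)$, to fix each $f^{-e}y_b$, and to have logarithmic Jacobian $t_b$ there. All four orbits in the sum $\Theta_x(y_b)$ are unchanged, and exactly one term changes, by $t_b$. ∎

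Call a patch *good* if $\Theta_x\not\equiv0$ on $Q(x)$ for every $(f,x)$ in it. Let $\mathcal O$ be the union of the good patches, and put $O_f=\{x:(f,x)\in\mathcal O\}$. These sets are open.

### 4.2. Marked points

For $1\le j\le q$, translate $p$ to the origin and write a small disc $W^j_{loc}(p)\subset\operatorname{int}D$ as a graph over a fixed ball in $\mathbb R^{d_j}$. A *mark* is the function $f\mapsto x(f)$ that gives the point of one of these graphs over a fixed nonzero rational vector.

There are countably many marks. They are continuous in $f$, and their values are dense in each $W^j_{loc}(p)$. They are unchanged by perturbations supported away from $\bigcup_{0\le k<\ell}f^kD$.

**Lemma 8.** *For each mark, the set of $f$ with $x(f)\in O_f$ is large.*

*Proof.* Openness is clear. Start with a smooth $f$ and put $x=x(f)$.

*Step 1: we can arrange $x\notin\Lambda$.* Suppose $x\in\Lambda$, and choose a backward $F$-iterate $w$ of $x$ outside $D$. Fix a large integer $m$. Take a ball $V$ about $w$ that misses $\bigcup_{k\ge0}f^kD$, the points $f^kw$ for $k\ge1$, and the sets $f^{-k}V$ for $1\le k\le m$.

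In a fixed chart of $W^s_{loc}(w)$, put $w_t=w+t$ for small $t\in\mathbb R^s$. Choose a smooth family $\phi_t$ supported in $V$, with $\phi_t(w_t)=w$ and $d_{C^0}(\phi_t,\mathrm{id})\le C|t|$. Here $C$ is independent of $V$ and $m$. Put $f_t=f\circ\phi_t$. The mark is unchanged, and $w_t$ lies on its backward $f_t$-orbit.

Suppose $x\in\Lambda_{f_t}$ for all small $t$. Then $w_t'=h_{f_t}^{-1}(w_t)\in\Lambda$ is continuous in $t$. By (H1), its $f$-orbit stays within $C|t|$ of the $f_t$-orbit of $w_t$. In positive time the latter is the $f$-orbit of $w$, so $w_t'\in W^s_{loc}(w)$. At time $-m$ we get $d(f^{-m}w_t',f^{-m}w_t)\le C|t|$. For small $t$ both of these points lie in $W^s_{loc}(f^{-m}w)$. Hence, if $m$ was chosen large,
$$|w_t'-w_t|\le C\theta^m|t|\le|t|/2.$$

By degree, the points $w_t'$ cover a neighbourhood of $w$ in $W^s_{loc}(w)$. Since $\Lambda$ contains its unstable manifolds, local product structure and invariance of domain show that $\Lambda$ has nonempty interior. It then contains the stable manifold of a periodic orbit in its interior, and so by (H3) it contains its whole basin. Thus $\Lambda$ is open and closed, contrary to $\Lambda\ne M$.

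*Step 2.* Now $x\notin\Lambda$. Choose a backward iterate $w\notin T$ of $x$, and a ball $V$ about $w$, outside $T$, with pairwise disjoint iterates. By (H2), there are points $w'$ arbitrarily close to $w$ in basins of repellers. Replace $f$ by $f\circ\phi$, where $\phi$ is $C^\infty$-close to the identity, is supported in $V$, and sends $w'$ to $w$. Then $x$ lies in the basin of a repeller. A generic choice of $D\phi(w')$ makes $x$ regular.

Finally, Lemma 7 lets us arrange $\Theta_x\not\equiv0$. By continuity, a small patch about the resulting pair is good. ∎

### 4.3. Symmetries cannot move marks

Let $\Gamma$ be the closure in $\mathcal U_1\times D\times D$, with the $C^2$ topology on $\mathcal U_1$, of
$$\{(f,x,gx): g\in G_f,\ x\in D,\ gx\in D\}.$$

**Lemma 9.** *Fix a mark $x(\cdot)$. Let $\mathcal V\times K$ lie in a good patch, with $\mathcal V$ open and $K$ compact. Suppose that for every $f\in\mathcal V$, the point $x(f)$ is regular and its orbit misses $K$. Then the condition*
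$$(f,x(f),x')\notin\Gamma\quad\text{for all }x'\in K$$
*is open in $\mathcal V$, and is $C^\infty$-dense among the smooth maps in $\mathcal V$.*

*Proof.* Openness holds because $\Gamma$ is closed and $K$ is compact. For density, start with a smooth $f\in\mathcal V$ such that $F$ is smoothly linearizable at $p$. Put $x=x(f)$, and fix a patch about $(f,x)$. We may assume that the two patches have the same $u$, since otherwise the condition already holds.

*Step 1: an upper bound for $a_g$.* Consider $f'$ near $f$ and $g\in G_{f'}$ that sends a point $\tilde x$ near $x$ to a point $x'$ near $K$. By goodness and compactness, $\max_{Q(x')}|\Theta_{x'}|>c$ for a uniform $c>0$. Since $\Theta_{\tilde x}(\tilde x)=0$, there is a uniform $\varepsilon_0>0$ such that $|\kappa_{\tilde x}(y)|\le\varepsilon_0$ implies both $|\Theta_{\tilde x}(y)|<c$ and $y\notin\partial Q(\tilde x)$.

If $a_g^{-1}$ mapped $\kappa_{x'}(Q(x'))$ into the $\varepsilon_0$-ball, Lemma 6 for $g^{-1}$ would give $|\Theta_{x'}|<c$ on all of $Q(x')$, which is false. So there is a uniform $L$ such that $|\mu_j(g)|\le L$ in Case I, and the exponent $k$ of $a_g$ is at most $L$ in Case II.

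In Case I, let $\mathcal L$ be the set of scalars of modulus at most $L$, including $0$. In Case II, let $\mathcal L$ consist of the maps $F^k|W^u(p)$ with $k\le L$, together with the constant map $p$.

*Step 2: a null set.* Let $\alpha$ be the Hölder exponent in (P2) for $f$ and the good patch. Fix $N>(s+2)/\alpha$.

By proper discontinuity, choose $\rho$ so small that the iterates of the ball $V=B(x,\rho)$ miss the $2\rho$-neighbourhood of $K$. Take $\rho$ also small enough for Lemma 7, and small compared with the test discs. Choose $\varepsilon>0$ such that, for $(f',x')$ near $\{f\}\times K$ and $y'\in Q(x')$,
$$|\kappa_{x'}(y')|\le\varepsilon\quad\Longrightarrow\quad d(x',y')<\rho\ \text{ and }\ y'\notin\partial Q(x').$$
Choose distinct points $y_1,\dots,y_N\in Q(x)\setminus\{x\}$, joined to $x$ by paths $\gamma_b$ in $Q(x)\cap V$ so short that $|a\kappa_x\gamma_b|<\varepsilon/2$ for every $a\in\mathcal L$.

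Consider the pairs $(x',a)\in K\times\mathcal L$ for which there are points $y_1',\dots,y'_N\in Q(x')$ with
$$\kappa_{x'}(y_b')=a\kappa_x(y_b),\qquad 1\le b\le N.\tag{5}$$
Let $\mathcal E\subset\mathbb R^N$ be the set of the resulting vectors $\big(\Theta_{x'}(y_b')-\Theta_x(y_b)\big)_b$. Everything here is computed for $f$. By (P1) and (P2), $\mathcal E$ is a countable union of $\alpha$-Hölder images of subsets of $\mathbb R^{s+2}$. Its Hausdorff dimension is less than $N$, so there are arbitrarily small $t\notin\mathcal E$.

*Step 3: the perturbation.* For such a $t$, take $f_t$ from Lemma 7. Its mark is still $x$. The orbits of all points within $2\rho$ of $K$, and the Jacobians along them, are unchanged. So for $x'\in K$, the set $Q(x')\cap B(x',\rho)$ and the functions $\kappa_{x'}$ and $\Theta_{x'}$ on it are the same for $f_t$ as for $f$.

Suppose $(f_t,x,x')\in\Gamma$ with $x'\in K$. Take $f_i\to f_t$, $x_i\to x$ and $g_i\in G_{f_i}$ with $g_ix_i\to x'$. By Step 1, a subsequence of $a_{g_i}$ converges to some $a\in\mathcal L$.

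Approximate each $\gamma_b$ by a path in $Q_{f_i}(x_i)$ starting at $x_i$. By the choice of $\varepsilon$, Lemma 6 applies to these paths. Passing to a limit gives points $y_b'\in Q(x')\cap B(x',\rho)$ that satisfy (5) and
$$\Theta_{x'}(y_b')=\Theta_x(y_b)+t_b,$$
with both $\Theta$'s computed for $f$. This says that $t\in\mathcal E$, a contradiction. ∎

For each mark, consider the open set of $(f,x')\in\mathcal O$ such that $x(f)\in O_f$ and $x'$ is not on the orbit of $x(f)$. It is a countable union of sets $\mathcal V\times K$ as in Lemma 9. By Lemmas 8 and 9, a generic $f\in\mathcal U_1$ therefore has the following property.

**(R)** *Every mark $x=x(f)$ lies in $O_f$. If $x'\in O_f$ and $(f,x,x')\in\Gamma$, then $x'$ lies on the $F$-orbit of $x$.*

### 4.4. End of the proof

Fix $f$ satisfying (R), and let $f_i\to f$ in $C^2$. As before, it suffices to prove the conclusion of Proposition B for $f_i$ with $i$ large. We pass to subsequences in arguments by contradiction.

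*Step 1: $\mu_1(G_i)$ is generated by $\lambda_1(f_i)$ for large $i$.* Otherwise, choose $g_i\in G_i$ with $\mu_1(g_i)$ outside this cyclic group. After multiplying by powers of $F_i$, we may assume that $\mu_1(g_i)\to\mu\ne0$.

We may also assume that $\mu$ is not a power of $\lambda_1(f)$. Indeed, if it is, we can first arrange $\mu_1(g_i)\to1$. Since $\mu_1(g_i)\ne1$, suitable powers of these numbers converge to a number at a small positive distance from $1$.

The set $O_f\cap W^1(p)$ is open, and it is dense near $p$. So there is a mark $x\in W^1(p)$ with $\mu x\in O_f$, in the linear coordinate of §2.3. Then $g_ix(f_i)\to\mu x$, which contradicts (R).

Thus $G_i=H_i\langle F_i\rangle$, where now $H_i=\ker\mu_1$. This group fixes $W_i^1(p)$ pointwise.

*Step 2: bounded orbits.* Choose a mark $x\in W^1(p)$ in the interior of every $W^j_{loc}(p)$. Choose a closed ball $B\subset O_f$ about $x$ in $D$ that is disjoint from its other $F$-iterates. We claim that there is a smaller open ball $B'$ about $x$ such that $gB'\subset B$ for all $g\in H_i$ and all large $i$.

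Otherwise there are $g_i\in H_i$ and $\tilde x_i\to x$ with $g_i\tilde x_i\notin B$. Since $g_i$ fixes $x(f_i)$, some point of the segment from $x(f_i)$ to $\tilde x_i$ is mapped to $\partial B$. In the limit, $(f,x,x')\in\Gamma$ for some $x'\in\partial B$. This contradicts (R).

*Step 3: all $\mu_j$ are trivial on $H_i$.* Choose a mark $x^j$ of $W^j_{loc}(p)$ that lies in $B'\setminus W^{j-1}(p)$. For any $g_i\in H_i$, the points $g_ix^j(f_i)$ eventually lie in $B$. By (R) and the choice of $B$, they converge to $x^j$. Since $\xi_j(p,x^j)\ne0$, Lemma 1 gives $\mu_j(g_i)\to1$. The sequence $g_i$ was arbitrary, so for large $i$ the group $\mu_j(H_i)$ lies within distance $1/2$ of $1$. Hence it is trivial.

*Step 4: conclusion.* Let $g\in H_i$ with $i$ large. By Steps 2 and 3 and Lemma 1(d), $g$ fixes $B'$ pointwise. If $y\in B'$ and $z\in W_i^1(y)$, then $\xi_1(y,gz)=\xi_1(y,z)$, so $gz=z$. The union of the leaves $W_i^1(y)$, $y\in B'$, is open in $W_i^s(p)$. It contains $p$, because $x(f_i)\in B'$. Thus $g$ is the identity near $p$ in $W_i^s(p)$, and by commutation on all of $W_i^s(p)$.

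This proves Proposition B and completes the proof of the Theorem. ∎
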